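\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[in]{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}
\setlist[enumerate]{label={\roman*.}, ref={(\roman*)}}

\newcommand{\df}{\stackrel{\text{def}}{=}}
\newcommand{\bx}{\mathbin{\square}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
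\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}

\title{Left-sided percolation of collisions and\\ the Tur\'an number of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The Tur\'an number $\ex(n,Q_d)$ is the largest number of edges of an $n$-vertex graph with no copy of the
  $d$-dimensional hypercube. Estimating it is a problem of Erd\H{o}s from 1964. The probabilistic lower bound
  has exponent $2-(2+o(1))/d$. The upper bounds of F\"uredi, Alon--Krivelevich--Sudakov, Sudakov--Tomon and
  Janzer--Sudakov all have exponent $2-(1+o(1))/d$, which is what the maximum degree alone provides.

  We show that this second expression is not the truth: $\ex(n,Q_d)=O(n^{2-1.188/d})$ for every large $d$. More
  generally, if $F$ is bipartite with maximum degree at most $s$ and $j\leq 0.46s$, then $F\bx Q_j$ has Tur\'an
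  exponent at most $2-(1-o(1))/(s+j/2)$ as $s\to\infty$. Thus each dimension of the cube factor costs only half
  of what it adds to the degree. The proof uses the left-sided H\"older inequality to spread a single collision
  in a random homomorphism over a whole side of $Q_j$, where entropy can detect it. We do not determine the
  optimal constant, which now lies between $1.188$ and $2$.
\end{abstract}

\section{Introduction}

In~\cite{Erd64}, Erd\H{o}s asked for estimates on the Tur\'an number $\ex(n,Q_d)$ of the $d$-dimensional
hypercube. For $d=3$, the best upper bound is still the bound $O(n^{8/5})$ of Erd\H{o}s--Simonovits~\cite{ES70}.
For general $d$, the deletion method gives $\ex(n,Q_d)=\Omega(n^{2-2/d})$. The starting point for upper bounds is
the following result, one of the first applications of dependent random choice (see~\cite{FS11} for a survey).

\begin{theorem}[F\"uredi~\cite{Fur91}, Alon--Krivelevich--Sudakov~\cite{AKS03}]\label{thm:Furedi}
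  If $H$ is a bipartite graph in which all vertices of one side have degree at most $d$, then
  $\ex(n,H)=O(n^{2-1/d})$.
\end{theorem}

A general theorem of Sudakov--Tomon~\cite{ST20} sharpens this to $\ex(n,Q_d)=o(n^{2-1/d})$ for $d\geq 3$.
Janzer--Sudakov then obtained a power saving.

\begin{theorem}[Janzer--Sudakov~\cite{JS24}]\label{thm:JS}
  For every $d\geq 3$, we have $\ex(n,Q_d)=O\bigl(n^{2-\frac{1}{d-1}+\frac{1}{(d-1)2^{d-1}}}\bigr)$.
\end{theorem}

All of these upper bounds have exponent $2-(1+o(1))/d$, so they leave open whether a large cube is
asymptotically any easier to find than an arbitrary bipartite graph of the same degree. The proof of
Theorem~\ref{thm:JS} cannot decide this. It shows that most homomorphisms from $Q_d$ to the host are injective,
and below density $n^{-1/(d-1)}$ this is false even for a random host, because the homomorphisms onto stars take
over.

Our first main result (Theorem~\ref{thm:cube}) answers the question: the constant $1$ can be replaced with
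$1.188$. In particular, by the norm graph construction~\cite{ARS99}, a large cube $Q_d$ has a smaller Tur\'an
exponent than $K_{a,b}$ with $a=\lceil 0.85d\rceil$ and $b>(a-1)!$. This falls short of a full solution of
Erd\H{o}s's problem, since the lower bound has constant $2$.

Our second main result (Theorem~\ref{thm:product}), which implies the first, bounds the Tur\'an exponent of the
Cartesian product $F\bx Q_j$ for any bipartite $F$ of maximum degree $s$, as long as $j$ is not too large. It
replaces the quantity $s+j$ coming from Theorem~\ref{thm:Furedi} with $(1+o(1))(s+j/2)$. The closest earlier
result of this kind is the bound $\ex(n,K_{s,t}\bx Q_1)=O(n^{2-1/(s+1/2)})$ for $t\geq s\geq 2$ of
Jiang--Ma--Yepremyan~\cite{JMY22}.

\medskip

Our main tool comes from the study of Sidorenko's Conjecture. Conlon--Lee~\cite{CL17} derived H\"older-type
inequalities by applying the Cauchy--Schwarz Inequality along reflections of a graph until one edge has spread to
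all edges. Coregliano~\cite{Cor22} developed the left-sided version of this process, in which one \emph{vertex}
spreads over one \emph{side} of the graph. It yields a H\"older inequality for conditions imposed on that side
only. For cubes, this inequality is a special case of Theorem~\ref{thm:Hatami}. We apply it to the factor $Q_j$ of a product, and the condition that we spread is a collision.

More precisely, we run dependent random choice in the graph whose vertices are the homomorphisms from $Q_j$ to
the host. This succeeds if a random homomorphism of $K_{2,s}\bx Q_j$ is likely to be injective. That graph is far
sparser than $Q_{s+j}$, which is why stars are no longer an obstacle. A single collision in it is too small an
event for entropy estimates, whose errors are proportional to $2^j$. After left-sided percolation, however, it
suffices to exclude collisions that occupy an entire side of $Q_j$.

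To exclude those, we first choose the host to be extremal for the number of homomorphisms from $Q_j$, and show
that a side of $Q_j$ rarely collapses to a point. The left-sided H\"older inequality upgrades this to an
anti-concentration bound for every subset of the side. We then show that the neighbors of a vertex become almost
independent after conditioning on a suitable set, in the spirit of the pinning lemmas of~\cite{Mon08,RT12}. This
allows a second, direct, use of dependent random choice.

\medskip

Section~\ref{sec:prelim} fixes notation and recalls the inequalities we quote, and Section~\ref{sec:main}
contains the precise statements. Section~\ref{sec:perc} reduces the embedding problem to four left-sided events.
Section~\ref{sec:drc} proves an entropic form of dependent random choice, and Section~\ref{sec:host} constructs
the extremal hosts. Section~\ref{sec:collisions} bounds the four events and completes the proofs. Some remaining
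questions are collected in Section~\ref{sec:conc}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Graphs and cubes}

We write $[k]\df\{1,\ldots,k\}$. For a tuple $X$ of vertices of a graph $G$, possibly with repetitions, $N_G(X)$
is the set of common neighbors of its entries. The set of homomorphisms from $P$ to $G$ is $\Hom(P,G)$. Its size
is $\hom(P,G)$, and $t(P,G)\df\hom(P,G)/v(G)^{v(P)}$. We write $\phi_v$ for the image of $v$ under $\phi$.

In the \emph{Cartesian product} $P\bx P'$, two pairs are adjacent when they agree in one coordinate and are
adjacent in the other. We let $G^P$ be the graph on $\Hom(P,G)$ in which $\phi$ and $\psi$ are adjacent when
$\phi_v\psi_v\in E(G)$ for every $v\in V(P)$. As in~\cite{KLL16}, we use the identifications
\begin{align*}
  \Hom(P\bx P',G)=\Hom(P',G^P)=\Hom(P,G^{P'}).
\end{align*}

Throughout, $j\geq 2$, $Q\df Q_j$ and $m\df 2^j$. We identify $V(Q)$ with $\FF_2^j$, with standard basis
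$e_1,\ldots,e_j$, and we write $\FF_2^U$ for the span of $\{e_i\mid i\in U\}$. The \emph{left side} $V_0$ and the
\emph{right side} $V_1$ of $Q$ consist of the vectors of even and odd weight, respectively. Coordinate
permutations and translations by elements of $V_0$ generate the \emph{even automorphisms} of $Q$, which act
transitively on each side. Translation by $e_1$ exchanges the two sides.

\subsection{Entropy}

Unless a base is displayed, logarithms and entropies $\HH$ are in base $n$, the number of vertices of the host
graph. The notation $o(1)$ refers to $n\to\infty$ with the forbidden graph fixed, and it is uniform in all other
choices. Besides the chain rule and monotonicity under conditioning, we use the inequality
\begin{align}\label{eq:Gibbs}
  \HH(X)+\EE\log g(X) & \leq\log\sum_a g(a),
\end{align}
where $g>0$ and $a$ ranges over the support of $X$. For random variables $X$ and $Z$, we let $\iota(X\mid Z)$ be
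the random variable equal to $-\log\PP[X=a\mid Z=b]$ when $(X,Z)=(a,b)$. Its expectation is $\HH(X\mid Z)$.

\begin{remark}\label{rmk:levels}
  Let $X$ be a random vertex of the host. Its \emph{level} given $Z$ is
  \begin{align*}
    \lambda & \df\min\{\lfloor\iota(X\mid Z)\log_2 n\rfloor,\lceil\log_2 n\rceil\}.
  \end{align*}
  The level takes $O(\log_2 n)$ values, so $\HH(\lambda)=o(1)$. Given $Z$ and $\lambda$, the vertex $X$ ranges
  over a set $U$ of size at most $\min\{n,2^{\lambda+1}\}$. Hence
  $\log\lvert U\rvert\leq\min\{1,\iota(X\mid Z)\}+o(1)$.
\end{remark}

\subsection{H\"older inequalities and folds}

The only result we need about graph norms is that cubes are weakly H\"older.

\begin{theorem}[Hatami~\cite{Hat10}, see also~\cite{CL17}]\label{thm:Hatami}
  Let $\Omega$ be a finite set, and let $g_e\colon\Omega\times\Omega\to\RR_+$ for each $e\in E(Q)$. Writing edges
  as $uv$ with $u\in V_0$, we have
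  \begin{align*}
    \sum_{\phi\colon V(Q)\to\Omega}\ \prod_{uv\in E(Q)}g_{uv}(\phi_u,\phi_v)
    & \leq
    \prod_{e\in E(Q)}\Biggl(\sum_{\phi\colon V(Q)\to\Omega}\ \prod_{uv\in E(Q)}g_e(\phi_u,\phi_v)\Biggr)^{1/e(Q)}.
  \end{align*}
\end{theorem}

Given \emph{lists} $A_v\subseteq V(G)$ for $v\in V(Q)$, let $\hom(Q,G;(A_v))$ count the homomorphisms with
$\phi_v\in A_v$ for all $v$. We write $\hom(Q,G;A,B)$ when all left lists equal $A$ and all right lists equal
$B$. Since $e(Q)=jm/2$, Theorem~\ref{thm:Hatami} gives
\begin{align}\label{eq:lists}
  \hom(Q,G;(A_v)) & \leq\prod_{uv\in E(Q)}\hom(Q,G;A_u,A_v)^{2/(jm)}.
\end{align}
When all right lists equal $B$, this becomes the \emph{left-weak H\"older} inequality of~\cite{Cor22} for $Q$:
\begin{align}\label{eq:leftHolder}
  \hom(Q,G;(A_v)) & \leq\prod_{u\in V_0}\hom(Q,G;A_u,B)^{2/m}.
\end{align}
Setting $g_e=1$ for the edges outside a subcube, we also get
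\begin{align}\label{eq:domination}
  t(K_2,G) & \leq t(Q_j,G)^{1/e(Q_j)}\leq t(Q_{j+1},G)^{1/e(Q_{j+1})}.
\end{align}

Finally, choose two coordinates and a \emph{pattern} $a\in\FF_2^2$. Let $L$ be the set of vertices of $Q$ that
show the pattern $a$ in these coordinates. Let $\sigma$ be the automorphism of $Q$ that exchanges the patterns
$a$ and $a+(1,1)$ and fixes the other two. Then $L$, $\Fix(\sigma)$ and $\sigma(L)$ partition $V(Q)$, and no edge
joins $L$ to $\sigma(L)$. Following~\cite{Cor22}, we call $(\sigma,L)$ a \emph{fold}.

\section{Main results}
\label{sec:main}

We prove the following two theorems.

\begin{theorem}\label{thm:cube}
  For every sufficiently large $d$, we have $\ex(n,Q_d)=O(n^{2-1.188/d})$.
\end{theorem}

\begin{theorem}\label{thm:product}
  For every $\varepsilon\in(0,1/2]$, there exists $s_0$ with the following property. If $s\geq s_0$,
  $j\leq 0.317(s+j)$ and $F$ is a bipartite graph of maximum degree at most $s$, then
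  \begin{align*}
    \ex(n,F\bx Q_j) & =O\Bigl(n^{2-\frac{1-\varepsilon}{s+j/2}}\Bigr).
  \end{align*}
\end{theorem}

The condition on $j$ holds whenever $j\leq 0.46s$.

\section{Percolating collisions}
\label{sec:perc}

In this section, we reduce the problem of embedding $F\bx Q$ to that of bounding the probabilities of four
events. The second item of the next lemma is the argument by which Janzer--Sudakov~\cite{JS24} showed that cubes
are reflective. We include its proof because we need it for coincidences under an arbitrary map.

\begin{lemma}\label{lem:perc}
  Let $\Gamma$ be a graph with at least one edge, and let $\phi$ be uniform in $\Hom(Q,\Gamma)$.
  \begin{enumerate}
  \item\label{it:sets} If $S\subseteq V_0$ and $A_u\subseteq V(\Gamma)$ for $u\in S$, then
    \begin{align*}
      \PP[\forall u\in S,\ \phi_u\in A_u] & \leq\prod_{u\in S}\PP[\forall w\in V_0,\ \phi_w\in A_u]^{2/m}.
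    \end{align*}
  \item\label{it:coincide} If $\pi$ is a function on $V(\Gamma)$ and $u,v\in V_0$ are distinct, then
    \begin{align*}
      \PP[\pi(\phi_u)=\pi(\phi_v)] & \leq\PP[\pi\circ\phi\text{ is constant on }V_0]^{4^{-j}}.
    \end{align*}
  \end{enumerate}
\end{lemma}

\begin{proof}
  Item~\ref{it:sets} is~\eqref{eq:leftHolder} with all other lists equal to $V(\Gamma)$.

  For item~\ref{it:coincide}, let $p(S)$ be the probability that $\pi\circ\phi$ is constant on $S\subseteq V_0$.
  Let $(\sigma,L)$ be a fold such that $S$ meets both $L\cup\Fix(\sigma)$ and $\sigma(L)\cup\Fix(\sigma)$. We
  claim that
  \begin{align}\label{eq:fold}
    p(S)^2 & \leq p(S'), & \text{where } S' & \df(S\setminus\sigma(L))\cup\sigma(S\cap L).
  \end{align}
  Fix a homomorphism $\psi$ of the subgraph induced by $\Fix(\sigma)$, and a value $z$ of $\pi$. Let $a(\psi,z)$
  count the extensions of $\psi$ to $L\cup\Fix(\sigma)$ for which all vertices of $S$ in this set have value $z$.
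  Define $b(\psi,z)$ in the same way using $\sigma(L)\cup\Fix(\sigma)$. Summing over $(\psi,z)$, we have
  \begin{align*}
    \sum ab & =p(S)\hom(Q,\Gamma), & \sum a^2 & =p(S')\hom(Q,\Gamma), & \sum b^2 & \leq\hom(Q,\Gamma),
  \end{align*}
  because the hypothesis on $S$ ensures that in each sum the homomorphism being counted determines $z$.
  So~\eqref{eq:fold} follows from the Cauchy--Schwarz Inequality.

  Let $S_k\df V_0\cap\FF_2^{[k]}$. Two coordinates in which $u$ and $v$ differ give a fold with $u\in L$ and
  $v\in\sigma(L)$. It turns $\{u,v\}$ into $\{u,\sigma(u)\}$, which is the image of $S_2$ under an even
  automorphism. For $2\leq k<j$, we pass from $S_k$ to $S_{k+1}$ with two folds in the coordinates $(k,k+1)$.
  The fold with pattern $(1,0)$ applies because it fixes $0\in S_k$. It produces all elements of $S_{k+1}$ whose
  pattern is not $(1,1)$. The fold with pattern $(0,0)$ then applies because it fixes $e_1+e_k$, and it produces
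  $S_{k+1}$. Thus we reach $S_j=V_0$ after fewer than $2j$ applications of~\eqref{eq:fold}.
\end{proof}

\begin{definition}\label{def:sample}
  Let $s\geq 2$, and let $G$ be a graph with at least one edge. A \emph{sample} is an element of
  $\Hom(K_{2,s}\bx Q,G)=\Hom(K_{2,s},G^Q)$. We write it as $(x,x',y)$ with $y=(y^1,\ldots,y^s)$, where
  $x,x',y^i\in\Hom(Q,G)$ and each of $x,x'$ is adjacent in $G^Q$ to each $y^i$. We consider the following sets of
  samples:
  \begin{align*}
    \cA_x & \df\{x_w=x'_w\text{ for all }w\in V_0\}, & \cB_x & \df\{x\text{ is constant on }V_0\},\\
    \cA_y & \df\{y^1_w=y^2_w\text{ for all }w\in V_0\}, & \cB_y & \df\{y^1\text{ is constant on }V_0\}.
  \end{align*}
  Unless stated otherwise, probabilities refer to a uniformly random sample.
\end{definition}

Note that given $y$, the homomorphisms $x$ and $x'$ are independent and uniform in $N_{G^Q}(y)$. Given $(x,x')$,
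the $y^i$ are independent and uniform in $N_{G^Q}(x,x')$. A random sample is also a uniform element of
$\Hom(Q,G^{K_{2,s}})$, so Lemma~\ref{lem:perc} applies to it.

\begin{proposition}\label{prop:embed}
  Let $F$ be a bipartite graph of maximum degree at most $s$. There exists $\eta=\eta(F,s,j)>0$ such that every
  bipartite graph $G$ in which each of $\cA_x,\cB_x,\cA_y,\cB_y$ has probability less than $\eta$ contains
  $F\bx Q$.
\end{proposition}

\begin{proof}
  Let $P$ and $P'$ be the sides of $F$. After adding isolated vertices, we may assume $\lvert P\rvert\geq s$. Let
  $\eta'\df(v(F)m)^{-4}$. By Lemma~\ref{lem:perc} and the symmetry between $V_0$ and $V_1$, we can choose $\eta$
  so that for all distinct $u,v\in V(Q)$, each of the events
  \begin{align*}
    x_v & =x'_v, & y^1_v & =y^2_v, & x_u & =x_v, & y^1_u & =y^1_v
  \end{align*}
  has probability less than $\eta'$. (The last two are impossible when $u$ and $v$ lie on different sides, since
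  $G$ is bipartite.)

  Pick $(x,x')$ as in a random sample, and then pick $y^a$ for $a\in P$ independently and uniformly in
  $N_{G^Q}(x,x')$. For each $b\in P'$, fix an $s$-element set $P_b\subseteq P$ containing the neighbors of $b$.
  Pick $x^b$ independently and uniformly among the common neighbors in $G^Q$ of $(y^a)_{a\in P_b}$. This defines
  a homomorphism $F\bx Q\to G$, and each $(x^b,(y^a)_{a\in P_b})$ has the law of $(x,y)$.

  Two given vertices of the same copy of $Q$ have the same image with probability less than $\eta'$. Since $x^b$
  is independent of the other copies given $(y^a)_{a\in P_b}$, the probability that $x^b_v$ equals the image of a
  given vertex of another copy is at most
  \begin{align*}
    \EE\max_z\PP[x_v=z\mid y] & \leq\EE\bigl[\PP[x_v=x'_v\mid y]^{1/2}\bigr]<\sqrt{\eta'}.
  \end{align*}
  Conditioning on $(x,x')$ gives the same bound for $y^a_v=y^{a'}_u$ when $a\neq a'$. By the union bound, the
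  homomorphism is injective with positive probability.
\end{proof}

\section{Dependent random choice with lists}
\label{sec:drc}

In this section, $H$ is a bipartite graph of maximum degree at most $d$, $T\in[d]$, and $G$ is an $H$-free graph
on $n$ vertices. The first lemma is the usual dependent random choice argument~\cite{AKS03,FS11}, phrased as a
moment bound.

\begin{lemma}\label{lem:drc}
  There exists $C=C(H,d)$ such that every $U\subseteq V(G)$ satisfies
  \begin{align*}
    \sum_{X\in U^d}\lvert N_G(X)\rvert^T & \leq C(\lvert U\rvert^d+n^T).
  \end{align*}
\end{lemma}

\begin{proof}
  Let $A$ and $B$ be the sides of $H$. After adding isolated vertices, we may assume $\lvert A\rvert\geq d$. Put
  $h\df v(H)$, $k\df 4h^2$ and $C\df 4h^{d+1}+4k^d$, and suppose that the inequality fails. The sum counts the
  pairs $(X,Y)\in U^d\times V(G)^T$ that are completely joined in $G$. At most $h^T\lvert U\rvert^d$ of them have
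  $\lvert N_G(X)\rvert<h$, and at most $k^dn^T$ have $\lvert N_G(Y)\cap U\rvert<k$. For a uniformly random pair,
  these two events therefore have probabilities at most $1/(4h)$ and $1/4$.

  Pick $Y$ as in a random pair, and map the vertices of $A$ independently and uniformly to $N_G(Y)\cap U$. The
  image of any $d$ distinct vertices of $A$ has the law of $X$. So with probability at least
  $1-1/4-1/4-h^2/k>0$, the map is injective and the image of the neighborhood of each $b\in B$ has at least $h$
  common neighbors. We can then embed $B$ greedily, a contradiction.
\end{proof}

\begin{lemma}\label{lem:entropydrc}
  Let $\omega\df T/d$. Let $X=(X_1,\ldots,X_d)$ be a random tuple of vertices of $G$ with
  $N_G(X)\neq\varnothing$, and let $Z$ be any random variable with finitely many values. Then
  \begin{align*}
    \HH(X\mid Z)+T\cdot\EE\log\lvert N_G(X)\rvert
    & \leq\sum_{i=1}^d\min\bigl\{1,\ \HH(X_i\mid Z)+\omega\cdot\PP[\iota(X_i\mid Z)<\omega]\bigr\}+o(1).
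  \end{align*}
\end{lemma}

\begin{proof}
  Let $k\df\lceil n^\omega\rceil$, and let $U_1,\ldots,U_d\subseteq V(G)$ have size at least $k$. Pick independent
  uniform $k$-element subsets $U_i'\subseteq U_i$, and apply Lemma~\ref{lem:drc} to their union. Each tuple of
  $\prod_iU_i$ lies in $\prod_iU_i'$ with probability $\prod_i(k/\lvert U_i\rvert)$, and $n^T\leq k^d$. Taking
  expectations, we get
  \begin{align}\label{eq:listdrc}
    \sum_{a\in U_1\times\cdots\times U_d}\lvert N_G(a)\rvert^T & \leq C(d^d+1)\prod_{i=1}^d\lvert U_i\rvert.
  \end{align}

  Now condition on $Z$ and on the levels of $X_1,\ldots,X_d$ given $Z$, which lowers the entropy of $X$ by
  $o(1)$. Let $U_i$ be the set given by Remark~\ref{rmk:levels}, enlarged to size $k$ if it is smaller. Then
  \begin{align*}
    \log\lvert U_i\rvert & \leq\min\{1,\max\{\iota(X_i\mid Z),\omega\}\}+o(1).
  \end{align*}
  The result follows by combining~\eqref{eq:Gibbs} with~\eqref{eq:listdrc} and averaging.
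\end{proof}

\section{Extremal hosts}
\label{sec:host}

Fix $s,j\geq 2$ and a non-empty bipartite graph $F$ of maximum degree at most $s$. Let $H\df F\bx Q$ and
$d\df s+j$, so that $H$ is bipartite with maximum degree at most $d$. Instead of maximizing the number of edges
of an $H$-free graph, we maximize the number of homomorphisms from $Q$.

\begin{definition}
  Let $M(n)$ be the maximum of $\hom(Q,G)$ over $H$-free bipartite graphs $G$ on $n$ vertices. Define
  \begin{align*}
    \rho & \df\limsup_{n\to\infty}\frac{\log_nM(n)}{m}, &
    \tau & \df 2(1-\rho), &
    \beta & \df\frac{\tau}{j}, &
    \gamma & \df\rho-s\beta=1-\Bigl(s+\frac{j}{2}\Bigr)\beta.
  \end{align*}
\end{definition}

Note that $\beta\geq 0$. By~\eqref{eq:domination}, every $H$-free bipartite graph on $n$ vertices has at most
$n^{2-\beta+o(1)}$ edges. Every graph has a bipartite subgraph with at least half of its edges, so
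\begin{align}\label{eq:exbeta}
  \ex(n,H) & \leq n^{2-\beta+o(1)}.
\end{align}
Our goal is therefore a lower bound on $\beta$. For the rest of this section, we assume $\tau<1$.

The advantage of the definition is that it also controls all subgraphs of the host: we have
$M(k)\leq n^{o(1)}k^{\rho m}$ uniformly for $k\leq 2n$.

\begin{lemma}\label{lem:lists}
  Let $G$ be an $H$-free bipartite graph on $n$ vertices, and let $A_v\subseteq V(G)$ for $v\in V(Q)$ be lists of
  size at most $D$, where $1\leq D\leq n$. Then
  \begin{align*}
    \hom(Q,G;(A_v)) & \leq n^{o(1)}D^{m/2}\prod_{v\in V_1}\lvert A_v\rvert^{1-\tau}.
  \end{align*}
  Moreover, every random $\phi\in\Hom(Q,G)$ with $\phi_v\in A_v$ for all $v$ satisfies
  \begin{align*}
    \HH(\phi) & \leq\frac{m}{2}\log D+(1-\tau)\sum_{v\in V_1}\HH(\phi_v)+o(1).
  \end{align*}
\end{lemma}

\begin{proof}
  Let $A$ and $B$ be non-empty sets of size at most $D$. Split $A$ into at most $2D/\lvert B\rvert$ parts of size
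  at most $\lvert B\rvert$. Sum over the assignments of parts to the vertices of $V_0$, and
  apply~\eqref{eq:leftHolder} to each term. This gives
  \begin{align*}
    \hom(Q,G;A,B) & \leq\Bigl(\frac{2D}{\lvert B\rvert}\Bigr)^{m/2}M(2\lvert B\rvert)
    \leq n^{o(1)}D^{m/2}\lvert B\rvert^{(1-\tau)m/2}.
  \end{align*}
  The first assertion now follows from~\eqref{eq:lists}. For the second, condition on the levels of $\phi_v$ for
  $v\in V_1$, intersect each right list with the corresponding set of Remark~\ref{rmk:levels}, apply the first
  assertion and average.
\end{proof}

\begin{lemma}\label{lem:host}
  There is a sequence of $H$-free bipartite graphs $G$ on $n\to\infty$ vertices with
  $\hom(Q,G)=n^{\rho m+o(1)}$ and maximum degree at most $n^{1-\beta+o(1)}$.
\end{lemma}

\begin{proof}
  Start with a sequence attaining the limit superior. Fix $\eta\in(0,1)$, and let $U$ consist of the
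  $\lceil n^{1-\eta}\rceil$ vertices of largest degree. By Lemma~\ref{lem:lists} with $D=n$, at most
  $n^{\rho m-(1-\tau)\eta+o(1)}$ homomorphisms send a given vertex of $V_1$ into $U$. By symmetry, the same holds
  for $V_0$. So deleting all edges that meet $U$ destroys a vanishing fraction of the homomorphisms.
  By~\eqref{eq:exbeta}, the remaining degrees are at most $n^{1-\beta+\eta+o(1)}$. It remains to let $\eta\to 0$
  slowly enough.
\end{proof}

We call the graphs of this sequence \emph{extremal hosts}. For an extremal host $G$, we let $D$ be the maximum of
$n^{1-\beta}$ and the largest degree of $G$, so that $\log D=1-\beta+o(1)$. We also put
\begin{align*}
  \zeta_{a,b} & \df\frac{\log\hom(K_{a,b}\bx Q,G)}{m}.
\end{align*}

\begin{lemma}\label{lem:lower}
  Extremal hosts satisfy
  \begin{align*}
    \zeta_{2,s} & \geq\zeta_{1,s}+\gamma-o(1), &
    \zeta_{2,s} & \geq s\rho+2\gamma-o(1), &
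    \zeta_{2,s} & \geq\zeta_{2,s-1}+\rho-2\beta-o(1).
  \end{align*}
\end{lemma}

\begin{proof}
  The graph $G^Q$ has $n^{\rho m+o(1)}$ vertices, and its degrees add up to $\hom(Q_{j+1},G)$.
  By~\eqref{eq:domination}, this sum is at least $n^{2m-(j+1)\beta m-o(1)}=n^{(2\rho-\beta)m-o(1)}$. So the
  average degree of $G^Q$ is at least $n^{(\rho-\beta)m-o(1)}$, and convexity gives
  \begin{align*}
    \zeta_{1,s} & \geq\rho+s(\rho-\beta)-o(1)=s\rho+\gamma-o(1), &
    \zeta_{2,1} & \geq 3\rho-2\beta-o(1).
  \end{align*}
  The Cauchy--Schwarz Inequality over $y$ gives $\zeta_{2,s}\geq 2\zeta_{1,s}-s\rho-o(1)$, and the first two
  assertions follow.

  For the third, note that $\hom(K_{2,b}\bx Q,G)$ is the sum of the $b$th powers of the codegrees in $G^Q$. Hence
  $b\mapsto\zeta_{2,b}$ is convex, where $\zeta_{2,0}=2\rho+o(1)$. Therefore
  $\zeta_{2,s}-\zeta_{2,s-1}\geq\zeta_{2,1}-\zeta_{2,0}\geq\rho-2\beta-o(1)$.
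\end{proof}

\section{Collisions are unlikely}
\label{sec:collisions}

We keep the notation of Section~\ref{sec:host}. Fix $\varepsilon\in(0,1/2]$, put $\kappa\df\varepsilon/4$, and
suppose that
\begin{align}\label{eq:standing}
  s\text{ is large in terms of }\varepsilon, &&
  \varepsilon s & \leq j\leq 0.317d, &
  \beta & \leq\frac{1-\varepsilon}{s+j/2}.
\end{align}
We will show that under these assumptions, all four events of Definition~\ref{def:sample} have probability $o(1)$
in extremal hosts. We start with the numerical consequences of~\eqref{eq:standing}.

\begin{lemma}\label{lem:numbers}
  We have $\tau<1/2$, $\gamma\geq 4\kappa$ and
  \begin{align}\label{eq:margin}
    2\gamma+s\beta\rho+\frac{s(1-\beta)}{2d}-1 & \geq 2\kappa.
  \end{align}
\end{lemma}

\begin{proof}
  Put $r\df j/d$, $b\df\beta d$ and $b_0\df 2/(2-r)\geq 1$, so that $b\leq(1-\varepsilon)b_0$. Then
  $\tau=rb<1/2$ and $\gamma=1-b/b_0\geq\varepsilon$. The left-hand side of~\eqref{eq:margin} equals
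  $g(b)-s\beta/(2d)$, where
  \begin{align*}
    g(b) & \df\frac{3-r-2b-r(1-r)b^2}{2}, &
    g(b_0) & =\frac{4-16r+11r^2-r^3}{2(2-r)^2}.
  \end{align*}
  The last numerator is decreasing on $[0,0.317]$ and exceeds $0.0015$ at $r=0.317$. Hence
  $g(b)\geq g(b_0)+\varepsilon b_0\geq\varepsilon$. Finally, $s\beta/(2d)\leq 1/(2s)\leq\varepsilon/2$.
\end{proof}

From now on, $G$ is an extremal host. The collisions among the $y^i$ can be bounded by a direct count.

\begin{lemma}\label{lem:y}
  We have $\PP[\cA_y]=o(1)$ and $\PP[\cB_y]=o(1)$.
\end{lemma}

\begin{proof}
  Fix $(x,x',y^2,\ldots,y^s)$. Each $y^1_v$ is a neighbor of $x_v$. So in either event there are at most $D$
  choices for the restriction of $y^1$ to $V_0$, and at most $D^{m/2}$ for its restriction to $V_1$. By
  Lemma~\ref{lem:lower}, the logarithm of either probability is at most
  \begin{align*}
    (1-\beta)\Bigl(\frac{m}{2}+1\Bigr)-(\rho-2\beta)m+o(1) & \leq 1-\frac{m}{2}(1-\tau-3\beta)+o(1).
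  \end{align*}
  This is negative and bounded away from $0$, because $\tau<1/2$, $\beta\leq 1/s$, and $s$ and $m$ are large.
\end{proof}

For $z\in V(G)$, let $\cC_z$ be the set of samples with $x_w=x'_w=z$ for all $w\in V_0$. We estimate the sizes of
$\cC_z$ and $\cA_x$ by the same decomposition.

\begin{lemma}\label{lem:decomposition}
  Let $\cS$ be $\cA_x$ or a non-empty $\cC_z$, and let $(x,x',y)$ be uniform in $\cS$. Fix $v\in V_1$ and define
  \begin{align*}
    R & \df(y^1_v,\ldots,y^s_v), & h & \df\HH(R\mid x),\\
    X & \df(x_{v+e_1},\ldots,x_{v+e_j},y^1_v,\ldots,y^s_v), & \theta & \df\EE\log\lvert N_G(X)\rvert.
  \end{align*}
  Then $N_G(X)\neq\varnothing$, and
  \begin{align}
    \log\lvert\cS\rvert & =\HH(x,y)+\frac{m}{2}\theta,\label{eq:twins}\\
    \HH(y\mid x) & \leq\frac{m}{2}\bigl(s(1-\beta)+(1-\tau)h\bigr)+o(1).\label{eq:ygivenx}
  \end{align}
\end{lemma}

\begin{proof}
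  We have $x_v\in N_G(X)$. The set $\cS$ is invariant under even automorphisms of $Q$, so $h$ and $\theta$ do not
  depend on $v$. Given $(x,y)$, the restriction of $x'$ to $V_0$ is determined. The remaining values $x'_v$ are
  independent, and each is uniform in the common neighborhood of the corresponding tuple $X$. This
  proves~\eqref{eq:twins}.

  Next, apply Lemma~\ref{lem:lists} to $y^i$ conditioned on $(x,y^1,\ldots,y^{i-1})$, with the neighborhood of
  $x_u$ as the list of $u$. Summing over $i\in[s]$ gives~\eqref{eq:ygivenx}, because for each $v\in V_1$ we have
  \begin{align*}
    \sum_{i=1}^s\HH(y^i_v\mid x,y^1,\ldots,y^{i-1}) & \leq\sum_{i=1}^s\HH(y^i_v\mid x,y^1_v,\ldots,y^{i-1}_v)=h.
    \qedhere
  \end{align*}
\end{proof}

We can now show that $x$ is spread out on the left side.

\begin{lemma}\label{lem:spread}
  For large $n$, every $S\subseteq V_0$ and every $(z_w)_{w\in S}\in V(G)^S$ satisfy
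  \begin{align}\label{eq:spread}
    \PP[\forall w\in S,\ x_w=z_w] & \leq n^{-\kappa\lvert S\rvert}.
  \end{align}
  In particular, $\PP[\cB_x]\leq n^{1-\kappa m/2}=o(1)$.
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lem:decomposition} to a non-empty $\cC_z$. Here $\HH(x)\leq m/2$, and $h\leq s(1-\beta)+o(1)$
  because the entries of $R$ are neighbors of $x_v$. Lemma~\ref{lem:entropydrc} with $T=d$ and constant $Z$ gives
  $\HH(X)+d\theta\leq d+o(1)$. Since $\HH(X)\geq h$, we get $\theta\leq 1-h/d+o(1)$. As $1-\tau\geq 1/d$, it
  follows that
  \begin{align*}
    \frac{\log\lvert\cC_z\rvert}{m}
    & \leq\frac{1}{2}+\frac{s(1-\beta)+(1-\tau)h}{2}+\frac{1-h/d}{2}+o(1)\\
    & \leq 1+s(1-\beta)\rho-\frac{s(1-\beta)}{2d}+o(1).
  \end{align*}
  Subtracting $\zeta_{2,s}\geq s\rho+2\gamma-o(1)$ and using~\eqref{eq:margin}, we conclude that
  $\PP[\cC_z]\leq n^{-\kappa m}$ for all $z$ when $n$ is large.

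  Since $x$ and $x'$ are independent and identically distributed given $y$, the Cauchy--Schwarz Inequality gives
  \begin{align*}
    \PP[\forall w\in V_0,\ x_w=z] & \leq\PP[\cC_z]^{1/2}\leq n^{-\kappa m/2}.
  \end{align*}
  Now~\eqref{eq:spread} follows from Lemma~\ref{lem:perc}\ref{it:sets}, and the bound on $\PP[\cB_x]$ follows by
  summing over $z$.
\end{proof}

The remaining event is the hardest. If $\cA_x$ were likely, the tuple $X$ would have many common neighbors. We
show that its entries are close enough to independent for this to contradict Lemma~\ref{lem:entropydrc}.

\begin{lemma}\label{lem:merge}
  For large $n$, we have $\PP[\cA_x]\leq 1/n$.
\end{lemma}

\begin{proof}
  We first choose constants that depend only on $\varepsilon$. Let $K\df\lceil 12/\kappa^2\rceil$ and
  $p\df\kappa^2/48$, and let $\ell$ be an integer with $(1-p^{2^K})^{\lfloor\ell/K\rfloor}\leq p$. Let also
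  $T\df\lfloor\kappa d/2\rfloor$ and $\omega\df T/d$, so that $\kappa/3\leq\omega\leq\kappa/2$.

  Suppose that $\PP[\cA_x]>1/n$. For the rest of the proof, $(x,x',y)$ is uniform in $\cA_x$, and we use the
  notation of Lemma~\ref{lem:decomposition}. For this distribution, Lemma~\ref{lem:spread} gives
  \begin{align}\label{eq:spreadA}
    \PP[\forall w\in S,\ x_w=z_w] & \leq n^{1-\kappa\lvert S\rvert}.
  \end{align}
  We have $\log\lvert\cA_x\rvert\geq m\zeta_{2,s}-1$ and $\HH(x,y)\leq m\zeta_{1,s}$. So~\eqref{eq:twins} and
  Lemma~\ref{lem:lower} give
  \begin{align}\label{eq:thetalarge}
    \theta & \geq 2\gamma-\frac{2}{m}-o(1)\geq\kappa.
  \end{align}
  Since $\HH(x)\leq m$ and $\theta\leq 1$, they also give $\HH(y\mid x)\geq m(s\rho-2)-o(1)$. Compare this
  with~\eqref{eq:ygivenx}, recalling that $2\rho=1+(1-\tau)$ and $\tau<1/2$. We obtain
  \begin{align}\label{eq:hlarge}
    h & \geq s-8-o(1).
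  \end{align}

  Next, we find the set on which to condition. For $w\in V_0$ and disjoint $I,U\subseteq[j]$, let
  \begin{align*}
    B(w;I,U) & \df V_0\cap\bigl((w+\FF_2^{I\cup U})\setminus(w+\FF_2^U)\bigr).
  \end{align*}
  We write $x_B$ for the restriction of $x$ to $B$. For $0\leq t\leq K$, define
  \begin{align*}
    f(t) & \df\HH(x_w\mid x_{B(w;I,U)}), & \text{where }\lvert I\rvert & =t\text{ and }\lvert U\rvert=j-\ell-t.
  \end{align*}
  By invariance under even automorphisms, $f(t)$ does not depend on the choice of $(w,I,U)$. For $i\in U$, we have
  \begin{align}\label{eq:nested}
    B(w;I\cup\{i\},U\setminus\{i\}) & \supseteq B(w;I,U)\cup\{w+e_i+e_k\mid k\in U\setminus\{i\}\}.
  \end{align}
  Thus $1\geq f(0)\geq\cdots\geq f(K)\geq 0$, and we can fix $t<K$ with $f(t)-f(t+1)\leq 1/K$. Fix also a set $U$
  of size $j-\ell-t$, and let
  \begin{align*}
    q & \df\PP[\iota(x_w\mid x_{B(w;I,U)})<\omega].
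  \end{align*}
  This does not depend on $w\in V_0$ or on the $t$-element set $I\subseteq[j]\setminus U$.

  \begin{claim}\label{clm:predictable}
    We have $q\leq\kappa/4$.
  \end{claim}

  \begin{proof}
    Select each coset of $\FF_2^U$ independently with probability $p$, and let $\Sigma$ be the set of vertices of
    $V_0$ in the selected cosets. Fix $\lfloor\ell/K\rfloor$ pairwise disjoint $t$-element subsets of
    $[j]\setminus U$. Call $w\in V_0$ \emph{covered} if $B(w;I,U)\subseteq\Sigma$ for one of these subsets $I$.
    Each $B(w;I,U)$ involves $2^t-1$ cosets, and disjoint subsets $I$ involve disjoint families of cosets. So $w$
    fails to be covered with probability at most $p$. We can therefore fix $\Sigma$ so that $\lvert\Sigma\rvert$
    and the number of uncovered vertices add up to at most $pm$.

    For each covered $w$, fix a set $B_w\subseteq\Sigma$ witnessing this. Let $\Pi$ be the random set of covered
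    vertices $w$ with $\iota(x_w\mid x_{B_w})<\omega$. Then
    \begin{align*}
      \EE\lvert\Pi\rvert & \geq q\Bigl(\frac{m}{2}-pm\Bigr)\geq\frac{qm}{4}.
    \end{align*}

    On the other hand, fix $S\subseteq V_0$. There are at most $n^{pm}$ possibilities for $x_\Sigma$. Given
    $x_\Sigma$, at most $n^\omega$ values of $x_w$ are compatible with $w\in\Pi$. Hence~\eqref{eq:spreadA} gives
    \begin{align*}
      \PP[\Pi=S] & \leq n^{pm+\omega\lvert S\rvert}\cdot n^{1-\kappa\lvert S\rvert}
      \leq n^{pm+1-\kappa\lvert S\rvert/2}.
    \end{align*}
    This is at most $1/n$ when $\lvert S\rvert\geq(2pm+4)/\kappa$. The number of sets $S$ does not depend on $n$,
    so $\EE\lvert\Pi\rvert\leq(2pm+4)/\kappa+o(1)\leq 3pm/\kappa$. Therefore $q\leq 12p/\kappa=\kappa/4$.
  \end{proof}

  Fix a $t$-element set $I\subseteq[j]\setminus U$, and let $W\df(x_{v+e_i})_{i\in U}$. The vertices $v+e_i$ with
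  $i\in U$ lie in the same coset of $\FF_2^U$, so the set $B\df B(v+e_i;I,U)$ does not depend on $i\in U$. Let
  $Z\df x_B$. By~\eqref{eq:nested} with $w=v+e_i$, each entry of $W$ has entropy at least $f(t+1)$ given $Z$ and
  the other entries. Both $W$ and $Z$ are functions of $x$, so~\eqref{eq:hlarge} yields
  \begin{align*}
    \HH(X\mid Z) & \geq\HH(W\mid Z)+\HH(R\mid x)\geq\lvert U\rvert\Bigl(f(t)-\frac{1}{K}\Bigr)+s-8-o(1).
  \end{align*}
  Now apply Lemma~\ref{lem:entropydrc}. Each entry of $W$ contributes at most $f(t)+\omega q$, and each of the
  other $s+\ell+t$ entries of $X$ contributes at most $1$. Thus
  \begin{align*}
    \HH(X\mid Z)+T\theta & \leq\lvert U\rvert(f(t)+\omega q)+s+\ell+t+o(1).
  \end{align*}
  Combining the last two inequalities with $\lvert U\rvert\leq d=T/\omega$ and Claim~\ref{clm:predictable}, we get
  \begin{align*}
    \theta & \leq\frac{1}{K\omega}+q+\frac{\ell+K+8}{T}+o(1)
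    \leq\frac{\kappa}{2}+\frac{\ell+K+8}{T}+o(1).
  \end{align*}
  Since $T$ is large in terms of $\varepsilon$, this contradicts~\eqref{eq:thetalarge}.
\end{proof}

The main results now follow.

\begin{proofof}{Theorem~\ref{thm:product}}
  If $j\leq\varepsilon s$, then $(1-\varepsilon)(s+j)\leq s+j/2$, and the result follows from
  Theorem~\ref{thm:Furedi}. So assume $j>\varepsilon s$, and suppose that $\beta\leq(1-\varepsilon)/(s+j/2)$. Then
  \eqref{eq:standing} holds. By Lemmas~\ref{lem:y}, \ref{lem:spread} and~\ref{lem:merge}, the events
  $\cA_x,\cB_x,\cA_y,\cB_y$ all have probability $o(1)$ in extremal hosts. By Proposition~\ref{prop:embed}, large
  extremal hosts contain $H=F\bx Q$, which is a contradiction. Hence $\beta>(1-\varepsilon)/(s+j/2)$, and the
  result follows from~\eqref{eq:exbeta}.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:cube}}
  Let $j\df\lfloor 0.317d\rfloor$ and $s\df d-j$. Then $Q_d=Q_s\bx Q_j$ and $s+j/2\leq 0.8415d+1/2$. Since
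  $0.8415\cdot 1.188<0.9998$, it suffices to apply Theorem~\ref{thm:product} with $F=Q_s$ and
  $\varepsilon=10^{-4}$.
\end{proofof}

\section{Conclusion and open problems}
\label{sec:conc}

We have used left-sided percolation to show that the Tur\'an exponent of a large cube is asymptotically smaller
than the one guaranteed by its degree. The main open question is whether $\ex(n,Q_d)\leq n^{2-(2-o(1))/d}$, which
would match the deletion bound.

The restriction $j\leq 0.317d$ is essential only in Lemma~\ref{lem:spread}, through~\eqref{eq:margin}, and it is
probably not optimal. However, a first moment computation in a random graph of density $n^{-\beta}$ indicates
that the samples in $\cC_z$ outnumber the injective ones once $\beta(s/2+j)>1$. We also need $\beta(s+j/2)<1$.
This suggests that uniform samples from $K_{2,s}\bx Q_j$ cannot give a constant larger than $4/3$.

Our value of $s_0$ is very large, so Theorem~\ref{thm:cube} says nothing about small cubes. For instance, we do
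not know whether $\ex(n,Q_4)=O(n^{5/3})$, the natural analogue of the bound of Erd\H{o}s--Simonovits for $Q_3$.

Finally, Proposition~\ref{prop:embed} only needs a degree bound on one side of $F$, while Lemma~\ref{lem:drc}
forces us to bound both. It would be interesting to know whether Theorem~\ref{thm:product} holds for $F=K_{s,t}$
with $t$ arbitrarily large, as it does for $j=1$ by~\cite{JMY22}.

\begin{thebibliography}{JMY22}

\bibitem[AKS03]{AKS03}
N.~Alon, M.~Krivelevich, and B.~Sudakov.
Tur\'an numbers of bipartite graphs and related Ramsey-type questions.
\emph{Combin. Probab. Comput.}, 12:477--494, 2003.

\bibitem[ARS99]{ARS99}
N.~Alon, L.~R\'onyai, and T.~Szab\'o.
Norm-graphs: variations and applications.
\emph{J. Combin. Theory Ser. B}, 76:280--290, 1999.

\bibitem[CL17]{CL17}
D.~Conlon and J.~Lee.
Finite reflection groups and graph norms.
\emph{Adv. Math.}, 315:130--165, 2017.

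\bibitem[Cor22]{Cor22}
L.~N. Coregliano.
Left-cut-percolation and induced-Sidorenko bigraphs.
arXiv preprint, 2022.

\bibitem[Erd64]{Erd64}
P.~Erd\H{o}s.
Extremal problems in graph theory.
In \emph{Theory of Graphs and its Applications (Smolenice, 1963)}, pages 29--36, 1964.

\bibitem[ES70]{ES70}
P.~Erd\H{o}s and M.~Simonovits.
Some extremal problems in graph theory.
In \emph{Combinatorial Theory and its Applications, I (Balatonf\"ured, 1969)}, pages 377--390. North-Holland, 1970.

\bibitem[FS11]{FS11}
J.~Fox and B.~Sudakov.
Dependent random choice.
\emph{Random Structures Algorithms}, 38:68--99, 2011.

\bibitem[F\"ur91]{Fur91}
Z.~F\"uredi.
On a Tur\'an type problem of Erd\H{o}s.
\emph{Combinatorica}, 11:75--79, 1991.

\bibitem[Hat10]{Hat10}
H.~Hatami.
Graph norms and Sidorenko's conjecture.
\emph{Israel J. Math.}, 175:125--150, 2010.

\bibitem[JMY22]{JMY22}
T.~Jiang, J.~Ma, and L.~Yepremyan.
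On Tur\'an exponents of bipartite graphs.
\emph{Combin. Probab. Comput.}, 31:333--344, 2022.

\bibitem[JS24]{JS24}
O.~Janzer and B.~Sudakov.
On the Tur\'an number of the hypercube.
\emph{Forum Math. Sigma}, 12, 2024. arXiv:2211.02015.

\bibitem[KLL16]{KLL16}
J.~H. Kim, C.~Lee, and J.~Lee.
Two approaches to Sidorenko's conjecture.
\emph{Trans. Amer. Math. Soc.}, 368:5057--5074, 2016.

\bibitem[Mon08]{Mon08}
A.~Montanari.
Estimating random variables from random sparse observations.
\emph{European Trans. Telecommun.}, 19:385--403, 2008.

\bibitem[RT12]{RT12}
P.~Raghavendra and N.~Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies.
In \emph{Proceedings of SODA 2012}, pages 373--387, 2012.

\bibitem[ST20]{ST20}
B.~Sudakov and I.~Tomon.
Tur\'an number of bipartite graphs with no $K_{t,t}$.
\emph{Proc. Amer. Math. Soc.}, 148:2811--2818, 2020.

\end{thebibliography}

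\end{document}
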